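# Local zeta functions, Newton polyhedra and the orders of monodromy eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zúñiga-Galindo showed that the twisted Igusa zeta function of a non-degenerate polynomial has no poles unless the order of the character divides the lattice distance of a facet of the Newton polyhedron. At places of good reduction, and in any number of variables, we obtain an intrinsic condition: the order must divide twice the order of a monodromy eigenvalue. This proves Denef's holomorphy conjecture for non-degenerate singularities and all characters of odd order. For every even order, we show that the factor two cannot be omitted.

## 1. Introduction

Let $K$ be a non-archimedean local field of any characteristic, with valuation ring $\mathcal O_K$, maximal ideal $\mathcal P_K=\pi\mathcal O_K$, and residue field $\mathbb F_q$ of characteristic $p$. Let $f\in\mathcal O_K[x_1,\dots,x_n]$ be a nonzero polynomial with $f(0)=0$, and let $\chi$ be a character of $\mathcal O_K^\times$ of order $d$. Put $ac(\pi^ju)=u$ for a unit $u$, and $\chi(0)=0$. Igusa's zeta function is
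$$Z(s,f,\chi)=\int_{\mathcal O_K^n}\chi(ac\,f(x))\,|f(x)|_K^s\,|dx|,\qquad \operatorname{Re}(s)>0 .$$
We write $Z_0(s,f,\chi)$ for the same integral over $\mathcal P_K^n$.

Let $A$ be the support of $f$, let $Q=\operatorname{conv}A$, and let $\Gamma(f)=Q+\mathbb R_+^n$ be the Newton polyhedron. For $a\in\mathbb R^n_+$, put $|a|=\sum a_i$ and $m(a)=\min_Q\langle a,\cdot\rangle$. Let $F(a)$ be the face of $Q$ on which this minimum is attained. The primitive normal vector of a facet $\gamma$ of $\Gamma(f)$ is denoted by $a_\gamma$.

Zúñiga-Galindo [ZG, Theorem A(ii)] proved that, for non-degenerate $f$ and nontrivial $\chi$, the function $Z(s,f,\chi)$ is a polynomial in $q^{-s}$ unless $d$ divides some nonzero $m(a_\gamma)$. These integers depend on the coordinates. Denef's holomorphy conjecture [D1, 4.4.2] proposes an intrinsic condition: for $f$ over a number field and almost all completions, there is no pole unless $d$ divides the order of a monodromy eigenvalue of $f$. Veys proved it for $n=2$ [Ve]. Castryck, Ibadula and Lemahieu proved it for non-degenerate polynomials with $n=3$ [CIL]. For other special classes see [DV], [AGGL]. In this paper we treat non-degenerate polynomials for all $n$.

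For a face $F$ of $Q$ or of $\Gamma(f)$, let $f_F$ be the sum of the terms of $f$ with exponent in $F$.

**Definition 1.1.** A polynomial $f$ over a field $k$ is *smooth along* $F$ if $f_F$ and its partial derivatives have no common zero in $(\bar k^\times)^n$. It is *non-degenerate* if it is smooth along all compact faces of $\Gamma(f)$. It is *strongly non-degenerate* if it is smooth along

1. all faces of $\Gamma(f)$, including $\Gamma(f)$ itself, and
2. all faces of $Q$ contained in a facet $\gamma$ of $\Gamma(f)$ with $m(a_\gamma)\ne0$.

Over $\mathbb C$ both properties hold for generic coefficients. Condition (2) follows from (1) when $A$ meets every coordinate axis.

An *eigenvalue* of a complex polynomial is an eigenvalue of the monodromy on the cohomology of the Milnor fibre at some point of its zero set. It is *nearby* if every neighbourhood of the origin contains such a point. In particular, $1$ is a nearby eigenvalue.

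**Theorem A.** *Suppose that $f$, its reduction $\bar f$, and a complex polynomial $f^{\mathbb C}$ have the same support. Suppose that $p\nmid d$, or that $p$ divides no nonzero $m(a_\gamma)$.*

*(i) If $\bar f$ and $f^{\mathbb C}$ are non-degenerate, then $Z_0(s,f,\chi)=0$ unless $d\mid 2\operatorname{ord}\lambda$ for some nearby eigenvalue $\lambda$ of $f^{\mathbb C}$.*

*(ii) If $\bar f$ and $f^{\mathbb C}$ are strongly non-degenerate, then $Z(s,f,\chi)$ is constant unless $d\mid2\operatorname{ord}\lambda$ for some eigenvalue $\lambda$ of $f^{\mathbb C}$.*

If $f$ is defined over a number field and is (strongly) non-degenerate, the theorem applies with $f^{\mathbb C}=f$ to almost all completions and to all $\chi$. Thus **Denef's conjecture holds for these polynomials and all characters of odd order**. Our second result shows that Theorem A is optimal for each remaining order.

**Theorem B.** *For every even $d$ there is a strongly non-degenerate $f\in\mathbb Z[x_1,\dots,x_n]$ with no eigenvalue of order divisible by $d$, such that $Z_0(s,f,\chi)$ and $Z(s,f,\chi)$ have a pole whenever $p$ is large and $\chi$ has order $d$. One can take $n=4$ if $d\ge4$, and $n=5$ if $d=2$.*

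By [CIL], no such example exists with $n=3$. Theorem A has two restrictions that [ZG] does not have: good reduction, and, in part (ii), condition (2). We do not know whether they can be removed if one only asks for the absence of poles.

The link between eigenvalues and local $h$-polynomials that we use is due to Stapledon [Sp] and Larson, Payne and Stapledon [LPS1]. Our treatment of character sums follows Denef and Loeser [DL1] and Fu [F]. Other borrowed ideas are credited where they occur.

Section 2 attaches a simplicial fan to $f$. Sections 3 and 4 show that certain cones of this fan, called critical, produce eigenvalues. Section 5 shows that the zeta function is constant in the absence of suitable critical cones, and proves Theorem A. Section 6 contains the examples that prove Theorem B.

## 2. Newton polyhedra

We treat (i), the *local case*, and (ii), the *global case*, together. A *weight* is a vector $a\in\mathbb Z_{>0}^n$ in the local case, and $a\in\mathbb Z_{\ge0}^n$ in the global case. Assume $d>1$.

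Substitute $x_i=\pi^{a_i}\xi_i$ with units $\xi_i$. Then $\pi^{-m(a)}f$ reduces to $\bar f_{F(a)}(\xi)$. On a residue class where this reduction has nonzero differential, Hensel's lemma shows that the values of $\pi^{-m(a)}f$ are equidistributed in a residue class. Hence the zeros of $\bar f_{F(a)}$ contribute nothing to the integral.

Suppose that $p\mid d$, so that $\chi$ is nontrivial on $1+\mathcal P_K$. If $m(a)>0$, then $F(a)$ lies in a facet with $m(a_\gamma)\neq0$, and $p\nmid m(a_\gamma)$ by hypothesis. By Euler's relation, $\bar f_{F(a)}$ has no critical point in the torus, so $a$ contributes nothing. This proves Theorem A when $p\mid d$.

From now on $p\nmid d$, so $\chi$ is a character of $\mathbb F_q^\times$. The coefficient of $q^{-ms}$ in the zeta function is then given by Hoornaert's formula (see [CIL, §2.3]):
$$c_m=q^{-n}\sum_{a:\ m(a)=m}q^{-|a|}L(F(a)),\qquad L(F)=\sum_{x\in(\mathbb F_q^\times)^n}\chi(\bar f_F(x)),\tag{2.1}$$
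where $a$ runs over weights.

Let $\mathcal F$ be the set of nonempty faces of the polytopes $F(a)$, for weights $a$ with $m(a)>0$. For $F\in\mathcal F$, let $C_F$ be the cone over $F$. Let $N(F)$ be the least positive value taken on $F$ by an integral linear form that is constant on $F$. Scaling by the corresponding cocharacter shows that
$$L(F)=0\quad\text{if } d\nmid N(F).\tag{2.2}$$

Take $\eta$ of small absolute value, positive in the local case and negative in the global case. Put
$$P=\{a\in\mathbb R^n:\ \langle a,v\rangle\ge1\ (v\in A),\quad \langle a,2e_j\rangle\ge\eta\ (1\le j\le n)\}.$$
The normal fan of $P$ is independent of the small number $|\eta|$. It has support $\mathbb R^n_+$ and contains all the cones $C_F$. If $m|\eta|<1$, the lattice points of $mP$ are the weights with $m(a)\ge m$.

Fix a simplicial subdivision $\Delta$ of this fan with no new rays. Mark each ray by the vector that defines the corresponding facet of $P$. This is either a *finite* generator $v\in A$ or an *infinite* generator $2e_j$. We identify a cone with its set of generators. Let $\nu$ be the function that is linear on each cone, equals $1$ on finite generators, and equals $0$ on infinite ones.

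A *box point* is a lattice point $b=\sum_{v\in\kappa}\beta_vv$ with $\kappa=\kappa(b)\in\Delta$ and $0<\beta_v<1$. We allow $b=0$. Put $\rho(b)=\exp(2\pi i\nu(b))$. The box points with $\kappa(b)\subseteq\tau$ form the finite group
$$G_\tau=\Big\{\beta\in(\mathbb Q/\mathbb Z)^\tau:\ \sum\beta_vv\in\mathbb Z^n\Big\}.$$
Let $N(\tau)$ be the order of the character $\rho$ of $G_\tau$. Then $N(\tau)\mid N(\tau')$ for $\tau\subseteq\tau'$, and $N(\tau)=N(F)$ if $\tau$ is a cone of maximal dimension in $C_F$.

A cone is *interior* if it lies in no coordinate hyperplane. For $\kappa\in\Delta$, the value at $1$ of the local $h$-polynomial is
$$\ell(\kappa)=\sum_{I\subseteq\{1,\dots,n\}}(-1)^{n-|I|}\,\#\{\tau\in\Delta:\ \kappa\subseteq\tau\subset\mathbb R^I,\ |\tau|=|I|\}.\tag{2.3}$$
We use the following theorem of Stanley and Athanasiadis; see [St] and [LPS2, §§1–2].

**Proposition 2.1.** *Take the face ring of the link of $\kappa$, in variables $D_v$, modulo the linear forms $\sum\langle a,v\rangle D_v$ with $a\perp\kappa$. The ideal generated by the monomials $\prod_{v\in\tau\setminus\kappa}D_v$, for interior $\tau\supseteq\kappa$, has dimension $\ell(\kappa)$. In particular $\ell(\kappa)\ge0$.*

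Write $V(\kappa)$ for the orbit closure of $\kappa$ in the complex toric variety of $\Delta$. It is complete if $\kappa$ is interior. The ring above acts on the rational Chow groups of $V(\kappa)$. Here $D_v$ acts as a positive multiple of the toric divisor of $v$, normalized so that the $i$-th coordinate character $y_i$ has divisor $\sum_v v_iD_v$.

## 3. Critical cones

For $v\in\tau\in\Delta$, put
$$U_v(\tau)=\{i:\ v_i=1,\ \ u_i=0\text{ for all }u\in\tau\setminus\{v\}\}.$$

**Definition 3.1.** A cone $\tau$ is *critical* if it is interior and $|U_v(\tau)|\neq1$ for every $v\in\tau$.

This is modelled on the "unique base direction" conditions of [LPS1], [LPS2]. The idea of covering a cone by two interior faces, used below, also comes from those papers. The use of even cycles for two-colouring goes back to Seymour [Se].

**Proposition 3.2.** *If $\tau$ is critical, there is a box point $b$ with $\ell(\kappa(b))>0$ and $N(\tau)\mid2\operatorname{ord}\rho(b)$.*

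*Proof.* We may assume that $\tau$ is a maximal critical cone. Write $N=N(\tau)$, $U_v=U_v(\tau)$ and $V_0=\{v\in\tau:U_v\ne\emptyset\}$.

*Step 1: the shape of $\tau$.* Let $u\in\mathbb R^n$ be such that $\min_{i\in U_v}u_i$ is attained at least twice for each $v\in V_0$. For small $\varepsilon>0$, the point $\sum_{v\in\tau}v+\varepsilon u$ lies in the relative interior of a cone $\tau'\supseteq\tau$. For $i\in U_v$, its $i$-th coordinate $1+\varepsilon u_i$ is at least the coefficient of $v$, with equality exactly when $i\in U_v(\tau')$. So $U_v(\tau')$ is either empty or the set where the minimum is attained. For all other generators of $\tau'$ the corresponding set is empty. Thus $\tau'$ is critical, whence $\tau'=\tau$ and $u\in\operatorname{span}\tau$.

Every vector in $\operatorname{span}\tau$ has constant coordinates on each $U_v$. If $|U_v|\ge3$, the choice $u=e_i$ with $i\in U_v$ would contradict this. Therefore
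$$U_v=\{i_v,i_v'\}\ \ (v\in V_0),\qquad \operatorname{span}\tau=\{u:\ u_{i_v}=u_{i'_v}\text{ for all }v\in V_0\}.$$
In particular $\dim V(\tau)=|V_0|$. We claim that
$$\deg\Big(\prod_{v\in V_0}D_v\cap[V(\tau)]\Big)\neq0.\tag{3.1}$$

For $v\in V_0$, the effective $\mathbb Q$-Cartier divisor $\operatorname{div}(y_{i_v}+y_{i'_v})-D_v$ is equivalent to $-D_v$. In homogeneous coordinates $z_u$, its equation on the orbit of $\tau'\supseteq\tau$ is $\sum_{i\in U_v(\tau')}y_i/z_v=0$. On the orbit of $\tau$, these divisors meet in the single point given by $y_{i_v}/y_{i'_v}=-1$. If $\tau'\supsetneq\tau$, then $\tau'$ is not critical, so one of the equations is a nonvanishing monomial. The intersection with $V(\tau)$ is therefore finite and nonempty, which proves (3.1).

*Step 2: a directed graph.* Delete the duplicate columns $i_v'$ from the matrix $(v_i)_{v\in\tau,\,i}$. The result is a nonsingular square matrix, so there is a bijection $v\mapsto i(v)$ from its rows to its columns with $v_{i(v)}>0$. Draw an arrow $v\to u$ when $u\ne v$ and $u_{i(v)}>0$.

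Call a strongly connected component with no outgoing arrow a *block*. Every vertex has a directed path to a block, and each $v\in V_0$ is a block by itself. For a block $B$, put
$$G_B=\Big\{\beta\in(\mathbb Q/\mathbb Z)^B:\ \sum_{u\in B}\beta_uu_{i(v)}=0\ \ (v\in B)\Big\}.$$
Its order is $|\det(u_{i(v)})_{u,v\in B}|$. The square matrix is block triangular with nonsingular diagonal blocks, and $\mathbb Q/\mathbb Z$ is divisible. Hence the projection $G_\tau\to\prod_BG_B$ is onto.

*Step 3: the box point.* We find $b\in G_\tau$ with nonzero image in every nontrivial $G_B$, and with $N\mid2\operatorname{ord}\rho(b)$. For each such $B$, choose a prime $l_B$ and a surjection $\phi_B:G_B\to\mathbb F_{l_B}$. We choose the $l$-primary part $b_l$ of $b$ separately for each prime $l$.

The forms $\phi_B$ with $l_B=l$ are linearly independent on $G_\tau/lG_\tau$, so we can give them all the value $1$. Nothing more is needed if $l\nmid N$, or if $l=2$ and $4\nmid N$.

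If $l$ is odd and divides $N$, we also need the nonzero linear form defined by $\rho^{N/l}$ not to vanish at $b_l$. If this form is independent of the $\phi_B$, we can prescribe its value. Otherwise it equals $\sum c_B\phi_B$. Should $\sum c_B$ vanish, change the value of one $\phi_B$ with $c_B\ne0$ from $1$ to $2$.

If $l=2$ and $4\mid N$, take a $2$-primary $b'$ with $\rho(b')^{N/2}\ne1$. The elements $b_2$ and $b_2+2b'$ have the same images under the $\phi_B$, and $\rho^{N/4}$ is nontrivial on one of them. We choose that one.

*Step 4: two interior faces.* Put $\kappa=\kappa(b)$. It meets every block with $G_B\ne0$, and it is disjoint from $V_0$.

Let $B$ be a block outside $V_0$ with $G_B=0$. Then $|B|\ge2$, so $B$ contains a directed cycle. If all its directed cycles had odd length, all nonzero terms of its determinant would be positive, and there would be at least two of them. Since the determinant is $\pm1$, the block contains an even directed cycle.

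Give the vertices of $\kappa\cup V_0$ both colours $1$ and $2$. In each remaining block, colour an even cycle alternately. Then repeatedly take an uncoloured vertex with an arrow to a coloured one, and give it the colour opposite to a colour of that vertex. In the end, for every $v$, both colours occur among $v$ and its out-neighbours. So the colour classes $\tau_1,\tau_2$ are interior cones, with
$$\tau_1\cup\tau_2=\tau,\qquad\tau_1\cap\tau_2=\kappa\cup V_0.$$
The degree of $\prod_{v\in\tau_1\setminus\kappa}D_v$ on the complete variety $V(\tau_2)$ is a positive multiple of the number in (3.1). This monomial is therefore a nonzero element of the ideal in Proposition 2.1. ∎

## 4. Eigenvalues of monodromy

In this section $f$ stands for $f^{\mathbb C}$, and $\operatorname{Eu}$ is the Euler characteristic. For $\lambda\neq1$ and $\xi\in f^{-1}(0)$, let $\varphi_\lambda(\xi)$ be the alternating sum of the multiplicities of $\lambda$ in the cohomology of the Milnor fibre at $\xi$. Extend $\varphi_\lambda$ by zero to $\mathbb C^n$.

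Let $f^I$ be the restriction of $f$ to the coordinate subspace $\mathbb C^I$, and put $\mathbb T^I=(\mathbb C^\times)^I$. Below, $\gamma$ runs over the facets of all the polyhedra $\Gamma(f^I)\subset\mathbb R^I$ with nonzero lattice distance $N_\gamma=m(a_\gamma)$. Put
$$J(\gamma)=\{j\in I:a_{\gamma,j}=0\},\qquad E_\gamma=\{x\in\mathbb T^I:f_\gamma(x)\ne0\}/\mathbb C^\times,$$
where $\mathbb C^\times$ acts through $a_\gamma$. Let $p_\gamma:E_\gamma\to\mathbb T^{J(\gamma)}\subset\mathbb C^n$ be the projection.

The next lemma is a form of the formulas of A'Campo and Varchenko [AC], [Va]; compare [E, §5].

**Lemma 4.1.** *For all $\xi$, assumed close to $0$ in the local case,*
$$\varphi_\lambda(\xi)=\sum_{\gamma:\ \lambda^{N_\gamma}=1}\operatorname{Eu}\big(p_\gamma^{-1}(\xi)\big).$$

*Proof.* We may assume that $f(\xi)=0$ and $\xi\in\mathbb T^J$. By [DL2, Theorem 1.1], the Lefschetz number of the $m$-th power of the monodromy is the Euler characteristic of the set of $m$-jets $x(t)$ at $\xi$ with $f(x(t))\equiv t^m \bmod t^{m+1}$. Stratify this set by the set $I$ of nonzero coordinates of the jet and by their orders $a\in\{0,\dots,m\}^I$. Then $a_j=0$ exactly for $j\in J$. We compute $m(a)$ and $F(a)$ for $f^I$. Only strata with $f^I\ne0$ and $m(a)\le m$ occur.

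The hypersurface $f_{F(a)}=0$ is smooth at the points of $\mathbb T^I$ with $x_J=\xi_J$. In the global case this is assumed. If it failed in the local case for arbitrarily small $\xi$, curve selection would give a singular point over $\mathbb C((t))$ whose order vector $a'$ is positive on $J$. Its leading coefficients would contradict smoothness along the compact face $F(a'+ca)$, for $c\gg0$.

If $m(a)<m$, the stratum is therefore fibred in affine spaces over $\{x\in\mathbb T^I:x_J=\xi_J,\ f_{F(a)}=0\}$. For $a\ne0$, the cocharacter $a$ acts on this set without fixed points, so its Euler characteristic is $0$. The term $a=0$ is independent of $m$ and concerns only the eigenvalue $1$.

If $m(a)=m$, the stratum is the product of an affine space and $\{x\in\mathbb T^I:x_J=\xi_J,\ f_{F(a)}=1\}$. Again a cocharacter acts without fixed points, unless $F(a)$ and the $e_j$, $j\in J$, span $\mathbb R^I$. In that case $a=(m/N_\gamma)a_\gamma$ for a facet $\gamma$ with $N_\gamma\mid m$, and the contribution is $N_\gamma\operatorname{Eu}(p_\gamma^{-1}(\xi))$. Every such facet with $J(\gamma)=J$ occurs, because $a_{\gamma,i}\le N_\gamma$. The Lefschetz numbers for all $m\ge1$ now give the formula. ∎

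For convenient or simplicial Newton polyhedra, results of the following kind are in [Sp] and [LPS1, §3].

**Proposition 4.2.** *If $b$ is a box point with $\ell(\kappa(b))>0$, then $\rho(b)$ is an eigenvalue of $f$. In the local case it is a nearby eigenvalue.*

*Proof.* We may assume $\lambda=\rho(b)\ne1$. Put $\Theta=\sum_{\rho(b')=\lambda}\ell(\kappa(b'))$, which is positive by Proposition 2.1. Let $h=\sum c_jx_j^2$ have generic coefficients, and let $M_h$ be its Milnor fibre in a small ball about $0$. It suffices to prove that
$$(-1)^{n-1}\Theta=\begin{cases}\displaystyle\int_{\{h\ne1\}}\varphi_\lambda\,d\operatorname{Eu}&\text{in the global case,}\\[3mm]\displaystyle\varphi_\lambda(0)-\int_{M_h}\varphi_\lambda\,d\operatorname{Eu}&\text{in the local case.}\end{cases}\tag{4.1}$$

By (2.3), $\Theta$ is the sum of $(-1)^{n-|I|}|\det\tau|/N(\tau)$ over all $I$ and all cones $\tau$ of dimension $|I|$ in $\mathbb R^I$ with $\lambda^{N(\tau)}=1$. Sets $I$ with $f^I=0$ do not contribute.

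The cones in $\mathbb R^I$ subdivide the normal fan of the polyhedron $P$ formed for $f^I$. The vertices of that polyhedron are the points $w+|\eta|a'$, where $w=a_\gamma/N_\gamma$ and $a'$ is a vertex of
$$\{a':\ \langle a',v\rangle\ge0\ (v\in A\cap\gamma),\quad 2a_j'\ge\operatorname{sgn}\eta\ (j\in J(\gamma))\}.$$
The normal cone at such a vertex is spanned by a face $F$ of $Q\cap\gamma$ and by vectors $2e_j$, $j\in J'\subseteq J(\gamma)$. These all lie on the hyperplane $\langle w+(\operatorname{sgn}\eta)a',\cdot\rangle=1$. So the maximal cones $\tau$ inside it have $N(\tau)=N_\gamma$, and the numbers $|\det\tau|$ add up to the normalized volume $\operatorname{Vol}(F,J')$ of $\operatorname{conv}(0,F,2e_j:j\in J')$ in $\mathbb R^I$.

Write $h_{J'}=\sum_{j\in J'}c_jx_j^2$. By our hypotheses and Bertini's theorem, $f_F+h_{J'}-1$ is smooth along all faces of its Newton polytope. By [Kh], the complement of its zero set in $\mathbb T^I$ has Euler characteristic $(-1)^{|I|}\operatorname{Vol}(F,J')$. This complement meets a $\mathbb C^\times$-orbit in a set of Euler characteristic $-N_\gamma$ if $f_F\ne0$ and $h_{J'}\ne1$ there, and $0$ otherwise. Hence
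$$(-1)^{|I|-1}\operatorname{Vol}(F,J')/N_\gamma=\operatorname{Eu}\big(\{f_F\ne0,\ h_{J'}\ne1\}/\mathbb C^\times\big).\tag{4.2}$$

In the global case, the points $w-a'$ are the vertices of the polar of $\operatorname{conv}(0,Q\cap\gamma,2e_j:j\in J(\gamma))$. So the pyramids belonging to $\gamma$ decompose this polytope. Apply (4.2) with $F=Q\cap\gamma$ and $J'=J(\gamma)$. The contribution of $\gamma$ to $(-1)^{n-1}\Theta$ is then $\operatorname{Eu}(p_\gamma^{-1}\{h\ne1\})$, and Lemma 4.1 gives (4.1).

In the local case, a facet with $J(\gamma)=\emptyset$ contributes $\operatorname{Eu}(E_\gamma)$, and these terms add up to $\varphi_\lambda(0)$. Let $J(\gamma)\ne\emptyset$. A multiple of $a'$ acts without fixed points on $\{f_F\ne0\}/\mathbb C^\times$, so by (4.2) the contribution of $\gamma$ is
$$-\sum_{a'}\operatorname{Eu}\big(\{f_F\ne0,\ h_{J'}=1\}/\mathbb C^\times\big).\tag{4.3}$$

Choose a smooth toric variety with torus $\mathbb T^I/\mathbb C^\times$, proper over $\mathbb C^{J(\gamma)}$, whose fan is compatible with the normal fans of $f_\gamma$ and $h_{J(\gamma)}$. Over the origin only compact faces of $\gamma$ occur. So the toric boundary and the closures of $\{f_\gamma=0\}$ and $\{h_{J(\gamma)}=0\}$ have normal crossings there.

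Compute $\operatorname{Eu}(p_\gamma^{-1}M_h)$ as in [AC], by integrating over the fibre above the origin. Points on two or more components contribute $0$. Points on exactly one contribute the order of $h$ along it. The divisor of a ray $a'$ thus contributes $\operatorname{Eu}(\{f_F\ne0,h_{J'}=1\}/\mathbb C^\times)$, where $f_F$ and $h_{J'}$ are the initial forms. By (4.2), this vanishes unless the ray comes from one of the vertices above. So (4.3) equals $-\operatorname{Eu}(p_\gamma^{-1}M_h)$, and Lemma 4.1 again gives (4.1). ∎

Propositions 3.2 and 4.2 give the following.

**Corollary 4.3.** *If $\tau$ is critical, then $N(\tau)\mid2\operatorname{ord}\lambda$ for an eigenvalue $\lambda$, which is nearby in the local case.*

## 5. Local zeta functions of non-degenerate polynomials

For $\sigma\le F$ in $\mathcal F$, let $g_{\sigma,F}(X)$ and $g^*_{\sigma,F}(X)$ be Stanley's $g$-polynomials of the interval $[\sigma,F]$ of the face lattice and of its dual. By [St, §8], the triangular matrices
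$$\big(g_{\sigma,F}\big)\quad\text{and}\quad\big((-1)^{\dim F-\dim\sigma}g^*_{\sigma,F}\big)\tag{5.1}$$
are inverse to each other. Let $\operatorname{vol}_d(F)$ be the normalized lattice volume of $F$ if $d\mid N(F)$, and $0$ otherwise. Define integers $n_\sigma$ by
$$\operatorname{vol}_d(F)=\sum_{\sigma\le F}n_\sigma\,g_{\sigma,F}(1).\tag{5.2}$$

**Lemma 5.1.** *There are complex numbers $T_\sigma$, with $T_\sigma=0$ whenever $n_\sigma=0$, such that*
$$L(F)=\frac{(q-1)^n}{(1-q)^{\dim F}}\sum_{\sigma\le F}T_\sigma\,g_{\sigma,F}(q).$$

*Proof.* Put $L'(F)=(q-1)^{\dim F-n}L(F)$ and
$$T_\sigma=(-1)^{\dim\sigma}\sum_{\theta\le\sigma}L'(\theta)\,g^*_{\theta,\sigma}(q).$$
The formula follows from (5.1). If $d\nmid N(\sigma)$, then $T_\sigma=0$ by (2.2). Otherwise we show that $T_\sigma$ is a trace on a space of dimension $n_\sigma$.

Choose $u\in\mathbb Z^n$ with $du$ in the affine span of $\sigma$. Let $Y$ be the projective toric variety of $\sigma$ over $\mathbb F_q$, and let $Y^\circ\subset Y$ be the affine open set $\bar f_\sigma\ne0$. The function $\chi(\bar f_\sigma/x^{du})$ defines a Kummer sheaf on the part of $Y^\circ$ in the open torus. Let $\mathcal I$ be its intersection complex on $Y^\circ$, placed in degree $0$ generically. Consider the orbit of a face $\theta\le\sigma$.

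If $d\mid N(\theta)$, we can take $u\in\operatorname{span}\theta$. The Kummer sheaf then extends to a lisse sheaf near this orbit. The stalk of the untwisted intersection complex there has Frobenius trace $g^*_{\theta,\sigma}(q)$ and Euler characteristic $g^*_{\theta,\sigma}(1)$ [DL1, §6]. So the orbit contributes $L'(\theta)g^*_{\theta,\sigma}(q)$ to the trace formula. By tameness and the volume formula [DL1, §2], it contributes $(-1)^{\dim\theta}\operatorname{vol}_d(\theta)g^*_{\theta,\sigma}(1)$ to the Euler characteristic.

If $d\nmid N(\theta)$, take a vertex $v$ of $\theta$. Up to a lisse factor, our sheaf is the Kummer sheaf of $x^{v-du}$, which is nontrivial on the connected stabilizer of the orbit. By equivariance, $\mathcal I$ vanishes on the orbit.

By non-degeneracy, the pair $(Y,\{\bar f_\sigma=0\})$ is étale locally, along the divisor, a product of a toric variety with $(\mathbb A^1,0)$. The monodromy around $0$ is nontrivial. So the extensions of $\mathcal I$ to $Y$ by zero and by derived direct image agree. Since $Y^\circ$ is affine, Artin's vanishing theorem shows that the geometric cohomology $H^*_c(Y^\circ,\mathcal I)$ is concentrated in degree $\dim\sigma$. Its Frobenius trace is $T_\sigma$, and its dimension is $n_\sigma$ by (5.1) and (5.2). ∎

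Fix $m\ge1$, and take $|\eta|<1/m$. Put
$$H_\sigma(X,Y)=\sum_{\substack{a:\ m(a)=m\\ F(a)\ge\sigma}}\frac{g_{\sigma,F(a)}(X)}{(1-X)^{\dim F(a)+1}}\,Y^{|a|}.$$
By (2.1) and Lemma 5.1,
$$c_m=(1-q^{-1})^n(1-q)\sum_{\sigma:\ n_\sigma\ne0}T_\sigma\,H_\sigma(q,q^{-1}).\tag{5.3}$$

We now realize $H_\sigma$ as a Hilbert series. A sheaf $\mathcal G$ on the fan of the cones $C_F$ consists of graded modules $\mathcal G_F$ over the polynomial functions on $\operatorname{span}F$, together with restriction maps. We use complex coefficients and give linear functions degree $1$. We need the following facts from [BBFK] and [BL].

- A pure sheaf, that is, a flabby sheaf with free stalks of finite rank, is a direct sum of shifts of simple sheaves $\mathcal L^\sigma$.
- The stalk $\mathcal L^\sigma_F$ vanishes unless $F\geq\sigma$. In that case its Hilbert series is $g_{\sigma,F}(X)/(1-X)^{\dim F+1}$.
- The direct image of a pure sheaf under a subdivision is pure.

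Let $\kappa\in\Delta$ lie in some $C_F$, and let $\mathcal M^\kappa$ be the direct image of the simple sheaf of $\kappa$ on the subdivision induced by $\Delta$. Explicitly, $\mathcal M^\kappa_F$ has as a basis the monomials $Z^k=\prod Z_v^{k_v}$ for which $\kappa\cup\operatorname{supp}k$ is a cone of $\Delta$ in $C_F$. The $i$-th coordinate function acts as $t_i=\sum_vv_iZ_v$. The rank of $\mathcal M_F^\kappa$ is the number of maximal cones in $C_F$ that contain $\kappa$.

Let $\mathcal M$ be the sum of the $\mathcal M^{\kappa(b)}$ over all box points $b\in\bigcup C_F$ with $\rho(b)=e^{2\pi i/d}$. A maximal cone $\tau$ in $C_F$ carries $|G_\tau|/N(F)$ such points if $d\mid N(F)$, and none otherwise. So $\mathcal M_F$ has rank $\operatorname{vol}_d(F)$. By (5.2),
$$\mathcal M\text{ has exactly }n_\sigma\text{ summands that are shifts of }\mathcal L^\sigma.\tag{5.4}$$

Let $R=\mathbb C[t_1,\dots,t_n,y_1,\dots,y_n]$. To a sheaf $\mathcal G$ attach the $R$-module
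$$\mathcal N(\mathcal G)=\bigoplus_{a:\ m(a)=m}\mathcal G_{F(a)}\,y^a .$$
Here $y_i$ acts by the restriction $\mathcal G_{F(a)}\to\mathcal G_{F(a+e_i)}$ if $m(a+e_i)=m$, and by zero otherwise. In the first case $t_i$ vanishes on $F(a+e_i)$. Hence $\omega=\sum t_iy_i$ kills $\mathcal N(\mathcal G)$.

For any $R$-module $\mathcal N$, consider on $\mathcal N\otimes\bigwedge\mathbb C^n$ the operator
$$\partial=\sum_i(t_i\iota_i+y_i\epsilon_i),$$
where $\iota_i$ is contraction and $\epsilon_i$ is exterior multiplication by the $i$-th basis vector. Then $\partial^2=\omega$. A similar differential occurs in the work of Borisov and Mavlyutov [BM].

We call a module killed by $\omega$ *acyclic* if $\ker\partial=\operatorname{im}\partial$. This property passes to direct summands. If it holds for all terms but one of a finite exact sequence of such modules, it holds for the remaining term.

**Lemma 5.2.** *If $\mathcal N(\mathcal L^\sigma)$ is acyclic, then $H_\sigma(q,q^{-1})=0$.*

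*Proof.* The module is finitely generated, by Dickson's lemma applied to the weights with a given face $F(a)$. Count $t_i$ by $X^2$, count $y_i$ by $Y^2$, and count each exterior generator by $X/Y$. The Hilbert series of the module is then $H_\sigma(X^2,Y^2)$, and $\partial$ is homogeneous, counted by $XY$.

Let $K_0$ and $K_1$ be the Hilbert series of the even and odd parts of $\ker\partial$. Exactness gives
$$(1-X/Y)^nH_\sigma(X^2,Y^2)=\big(1-(XY)^{-1}\big)(K_0-K_1).$$
Each $K_j$ is a Laurent polynomial divided by $(1-X^2)^n(1-Y^2)^n$. Now put $X=q^{1/2}$ and $Y=q^{-1/2}$. ∎

**Proposition 5.3.** *Let $b\ne0$ be a box point in $\bigcup C_F$, and let $\kappa=\kappa(b)$. If no cone containing $\kappa$ is critical, then $\mathcal N(\mathcal M^\kappa)$ is acyclic.*

*Proof.* Call a finite generator $v$ *tight* at $a$ if $\langle a,v\rangle=m$. The module $\mathcal N=\mathcal N(\mathcal M^\kappa)$ has as a basis the $Z^ky^a$ for which $a\in mP\cap\mathbb Z^n$ and $\kappa\cup\operatorname{supp}k$ is a cone of finite generators, all tight at $a$.

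For $\tau\supseteq\kappa$, define $\mathcal N_\tau$ in the same way, with two changes. We require $\operatorname{supp}k\subseteq\tau$, and we impose on $a\in\mathbb Z^n$ only those inequalities of $mP$ that belong to generators of $\tau$. As before, a product that is not a basis monomial is zero.

*Step 1: reduction to one cone.* We claim that the Čech complex of the $\mathcal N_\tau$, formed from the maximal cones containing $\kappa$, is a resolution of $\mathcal N$. This is the usual argument for Demazure's vanishing theorem.

Fix $(k,a)$ such that $\kappa'=\kappa\cup\operatorname{supp}k\in\Delta$ is tight at $a$. The function
$$\psi(u)=\langle a,u\rangle-\min_{mP}\langle\cdot,u\rangle$$
is convex on $\mathbb R^n_+$, linear on each cone, and zero on $\kappa'$. The monomial $Z^ky^a$ occurs in $\mathcal N_\tau$ exactly when $\tau\supseteq\kappa'$ and $\psi|_\tau\ge0$. Moreover, $\psi$ induces a convex function on the convex support of the quotient fan $\operatorname{Star}(\kappa')$.

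If this function is nonnegative, then $a\in mP$, and the $(k,a)$-part of the Čech complex is the cochain complex of a simplex. Otherwise $a\notin mP$, and we get the cochain complex of that simplex relative to the nerve of the covering of $\{\psi<0\}$ by maximal cones. This set is nonempty and convex, so the nerve is contractible and the relative complex is exact. The claim follows, and it remains to show that each $\mathcal N_\tau$ is acyclic.

*Step 2: a complete intersection.* Complete $\tau$ to a basis of $\mathbb Q^n$ by a set $\tau^c$ of integral vectors. Let $\tau_f$ be the set of finite generators of $\tau$. Put
$$S=\mathbb C\big[Z_v\ (v\in\tau_f),\ \ z_v\ (v\in\tau\setminus\kappa),\ \ z_v^{\pm1}\ (v\in\tau^c)\big],\qquad \bar S=S/(Z_vz_v:\ v\in\tau_f\setminus\kappa).$$
Make $S$ an $R$-algebra by $t_i=\sum v_iZ_v$ and $y_i=\prod z_v^{v_i}$, with the convention $z_v=0$ for $v\in\kappa$.

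Put $m_v=m$ for finite generators, $m_v=\lceil m\eta\rceil$ for infinite ones, and $m_v=0$ on $\tau^c$. The map
$$Z^ky^a\longmapsto Z^k\prod_v z_v^{\langle a,v\rangle-m_v}$$
identifies $\mathcal N_\tau$ with the span of the monomials of $\bar S$ whose $z$-exponent lies in one coset of the lattice $\{(\langle a,v\rangle)_v:a\in\mathbb Z^n\}$. This span is a direct summand over $R$. So it suffices to prove that $\bar S$ is acyclic, which can be checked at each closed point of $\operatorname{Spec}\bar S$.

If some $y_i$ is nonzero at the point, then $y_i^{-1}\iota_i$ is a contracting homotopy.

Otherwise the cone $\tau'=\kappa\cup\{v:z_v=0\text{ at the point}\}$ is interior. It is not critical, so $U_v(\tau')=\{i\}$ for some $v$ and $i$. This generator is finite, because $v_i=1$. It is not in $\kappa$, because $b_i$ would then equal $\beta_v\notin\mathbb Z$. With $W=\sum_jy_j$, we have in $S$
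$$\omega=\sum_{u\in\tau_f\setminus\kappa}Z_uz_u\,\frac{\partial W}{\partial z_u}.$$
Exactly one term of $\partial W/\partial z_v$, namely $y_i/z_v$, is nonzero at our point. So we can locally replace $Z_vz_v$ by $\omega$ among the equations of the complete intersection $\bar S$. Thus $\omega\ne0$, and $\bar S$ is locally the quotient of $S/(\omega)$ by a regular sequence.

Finally, $S/(\omega)$ is acyclic. Indeed, if $\partial\alpha=\omega\alpha'$ in $S\otimes\bigwedge\mathbb C^n$, then applying $\partial$ and cancelling $\omega$ gives $\alpha=\partial\alpha'$. Acyclicity is preserved on dividing by a nonzerodivisor, so $\bar S$ is acyclic at the point. ∎

### Proof of Theorem A

The case $p\mid d$ was settled in Section 2. Suppose that $d\nmid2\operatorname{ord}\lambda$ for all the eigenvalues in question. By Corollary 4.3, no cone $\tau$ with $d\mid N(\tau)$ is critical.

If $\rho(b)=e^{2\pi i/d}$, then $d\mid N(\tau)$ for every $\tau\supseteq\kappa(b)$. So $\mathcal N(\mathcal M)$ is acyclic by Proposition 5.3. By (5.4), so is $\mathcal N(\mathcal L^\sigma)$ whenever $n_\sigma\ne0$. Lemma 5.2 and (5.3) now give $c_m=0$ for every $m\ge1$. In the local case $c_0=0$ as well. ∎

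## 6. Examples

The polynomials below have the form $f=x^2u^\delta+y^2v+f_0$, where $\delta\in\{0,1\}$ and $f_0$ does not involve $x$ or $y$. Their exponent vectors are affinely independent. Hence they are strongly non-degenerate over $\mathbb C$ and modulo all large $p$. We use three observations.

(a) Every eigenvalue $\lambda\ne1$ satisfies $\varphi_\lambda(\xi)\ne0$ at some point $\xi$ [D2]. So Lemma 4.1 controls all eigenvalues.

(b) Let $\gamma$ be a compact simplicial facet of $\Gamma(f_0)$ with primitive normal $a$. Suppose that $N_\gamma-\delta a_u$ and $N_\gamma-a_v$ are odd and positive. Adjoining $x^2u^\delta$, or $y^2v$, or both, gives three facets of lattice distance $2N_\gamma$. By (4.2), their numbers $\operatorname{Eu}(E)$ are in the ratio $2:2:-4$, so they cancel in Lemma 4.1. Related cancellations for two square terms occur in [CIL].

(c) By (2.1), each zeta function is a linear combination of generating series of relatively open cones. It therefore has a finite limit as $q^{-s}\to\infty$. So it has a pole as soon as $c_m\ne0$ for some $m\ge1$.

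**Example 6.1** ($d=2r\ge4$). Put $(\delta,c)=(1,1)$ if $r$ is even, and $(\delta,c)=(0,2)$ if $r$ is odd. Let $N_1=r(2c+1)$, $N_2=r(2c+5)$, and
$$f=x^2u^\delta+y^2v+uv^{(N_1-1)/c}+u^rv^{2r}+u^{N_2-c-2}v .$$
For $d=4$ this is $x^2u+y^2v+uv^5+u^2v^4+u^{11}v$.

The two compact edges of $\Gamma(f_0)$ have normals $(1,c)$ and $(1,c+2)$ and lattice distances $N_1$ and $N_2$. Observation (b) applies to both. For every other facet in Lemma 4.1, the $u$- and $v$-coordinates of $a_\gamma/N_\gamma$ are $0$ or $1$, so $N_\gamma\le2$. Thus the order of every eigenvalue divides $N_1$, $N_2$ or $2$. None of these is divisible by $d$.

Take $m=4r(c+1)$. A face not containing $u^rv^{2r}$ has $N(F)\le2$ and contributes nothing to $c_m$. If $F(a)$ contains this monomial and $m(a)=m$, then
$$a_u+2a_v=4c+4,\qquad ca_u\le a_v\le(c+2)a_u .$$
This forces $(a_u,a_v)=(2,2c+1)$. So $F(a)$ contains no other monomial of $f_0$. It does not contain $y^2v$, which has odd weight.

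The vertex $u^rv^{2r}$ has $N(F)=r$. Hence only the edge $F$ joining it to $x^2u^\delta$ contributes, and $c_m$ is a positive multiple of $L(F)$. Since $r-\delta$ is odd, this edge has lattice length $1$ and $N(F)=2r$. Therefore, for some integer $j$,
$$L(F)=(q-1)^3\sum_{z\in\mathbb F_q^\times}\chi\big(z^j(1+z)\big).$$
This Jacobi sum is nonzero, so $c_m\ne0$ in both the local and the global case.

**Example 6.2** ($d=2$). Let
$$f=x^2u+y^2v+t\,G(u,v)+uv^2t^5,\qquad G=v^3+u^2v^2+u^7 .$$
In the coordinates $(u,v,t)$, the facets of $\Gamma(f_0)$ with nonzero lattice distance have normals
$$(4,8,1),\quad(4,10,1),\quad(1,1,0),\quad(1,3,0),\quad(0,0,1),$$
and distances $25,\,29,\,3,\,7,\,1$. Observation (b) applies to the first two.

All remaining facets in Lemma 4.1 have $N_\gamma\in\{1,2,3,7\}$. Those with $N_\gamma=2$ lie over points with $t=0$ and $(u,v)\ne(0,0)$. If $f$ is singular at such a point, then $G=0$, $uv\neq0$ and $x=y=0$. There $f$ is a sum of four squares in suitable local coordinates, and its only eigenvalue is $1$. So all eigenvalues of $f$ have odd order.

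We compute $c_8$ for the quadratic character. Suppose that the monomials of $f_0$ in $F(a)$ lie in one of the sets
$$\{v^3t,\ uv^2t^5\},\qquad\{u^7t,\ uv^2t^5\},\qquad\{u^2v^2t\}.$$
Then $N(F(a))$ is odd, as the forms $(1,1,0)$, $(1,3,0)$ and $(1,1,1)$ show. Otherwise $F(a)$ contains $u^2v^2t$ and another monomial of $f_0$. With $m(a)=8$, this forces $(a_u,a_v,a_t)$ to be $(0,0,8)$ or $(1,2,2)$.

The first possibility occurs only in the global case. Its total contribution is proportional to
$$\sum_{u,v,t\in\mathbb F_q^\times}\ \sum_{x,y\in\mathbb F_q}\chi(x^2u+y^2v+tG).$$
A non-degenerate binary quadratic form represents all nonzero values equally often. So the inner sum is $\chi(tG)$ times a function of $(u,v)$, and the sum over $t$ vanishes.

For the second possibility, $x^2u$ has odd weight and is not in $F(a)$. The only face that contributes is $F=\{y^2v,\ v^3t,\ u^2v^2t\}$. Summing first over $t$ gives
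$$L(F)=(q-1)\sum_{y,u,v,t\in\mathbb F_q^\times}\chi\big(y^2v+tv^2(v+u^2)\big)=q(q-1)^3\chi(-1)\neq0 .$$
Hence $c_8\ne0$ in both cases.

### Proof of Theorem B

The theorem follows from Examples 6.1 and 6.2 and observation (c). ∎
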